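\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\pa}{\partial}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}{\widehat}
\renewcommand{\Re}{\operatorname{Re}}
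\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title[Ramadanov's conjecture for pinched domains]
{The logarithmic term of the Bergman kernel and\\
Ramadanov's conjecture for pinched domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ramadanov conjectured that a strictly pseudoconvex domain in $\bC^{n+1}$ has spherical boundary if its Bergman kernel has no logarithmic singularity. This is known for $n=1$. We prove it in every higher dimension for domains whose principal curvatures are pinched between $1$ and $1+\varepsilon(n)$. Only the boundary value of the logarithmic coefficient is assumed to vanish, and no derivative of the boundary beyond the second is assumed to be bounded. The same result holds for the obstruction function of the Cheng--Yau equation. The main step is to show that a sequence of such hypersurfaces that converges in $C^2$ also converges in $C^\infty$ as a sequence of CR manifolds.
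\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main theorem}
The singularity of a reproducing kernel is built from local geometric invariants, and one would like to know how much of the geometry it determines. Two expansions have been studied from this point of view.

\smallskip\noindent
(1) The Bergman kernel of a high power of a positive line bundle has the Tian--Yau--Zelditch expansion. Alexakis and Hirachi \cite{AH} showed that each coefficient is a Chern polynomial plus a divergence. Past the dimension of the manifold only the divergence is left, so the vanishing of these coefficients has no evident topological obstruction.

\smallskip\noindent
(2) On a bounded strictly pseudoconvex domain $\Omega=\{\rho>0\}\subset\bC^{n+1}$ with smooth boundary, Fefferman \cite{F1} proved that the Bergman kernel on the diagonal has the form
$$
K=\varphi\,\rho^{-n-2}+\psi\log\rho,\qquad \varphi,\psi\in C^\infty(\ol\Omega).
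$$
For disc bundles, $\psi$ corresponds to the tail of the expansion in (1), twisted by the canonical bundle.

\smallskip
The logarithmic term is absent if $\pa\Omega$ is \emph{spherical}, that is, locally CR equivalent to the sphere. The converse is due to Ramadanov \cite{Ra}; we give its usual form.

\begin{conjecture}
If $\psi$ vanishes to infinite order on $\pa\Omega$, then $\pa\Omega$ is spherical.
\end{conjecture}

For $n=1$ this was proved by Burns and Graham \cite{Gr} and by Boutet de Monvel \cite{BdM}, by a local computation. For $n\ge2$ there can be no local proof, since Engli\v{s} and Zhang \cite{EZ} found non-spherical circle bundles with no logarithmic term. More such examples are given in \cite{EXX} and \cite{LS}. We prove the following.

\medskip\noindent
{\bf Main Theorem.} {\em For each $n\ge2$ there is an $\varepsilon>0$ with the following property. Let $\Omega\subset\bC^{n+1}$ be a bounded domain with smooth boundary whose principal curvatures lie in $[1,1+\varepsilon]$. If $\psi=0$ on $\pa\Omega$, then $\Omega$ is biholomorphic to the ball.

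More generally, every smoothly bounded strictly pseudoconvex domain biholomorphic to the ball has a $C^2$ neighborhood in which the same implication holds.}

\medskip
Here a $C^2$ neighborhood consists of the smoothly bounded domains that have a defining function $C^2$ close to a given one. This is the weakest of the $C^k$ topologies in which strict pseudoconvexity is an open condition. The equation $\psi|_{\pa\Omega}=0$ has order $2n+6$, so under our hypothesis its nonlinear terms are not small, and the Chern--Moser curvature is not bounded a priori.

The proof also gives information far from the ball.

\begin{theorem}\label{closed}
Let $n\ge2$, and let $\Omega_j$ and $\Omega$ be smoothly bounded strictly pseudoconvex domains in $\bC^{n+1}$ with $\Omega_j\to\Omega$ in $C^2$. Suppose that $\psi=0$ on each $\pa\Omega_j$. Then, along a subsequence, there are diffeomorphisms $\pa\Omega\to\pa\Omega_j$ under which the CR structures converge in $C^\infty$ to that of $\pa\Omega$. In particular, $\psi=0$ on $\pa\Omega$.

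Consequently, Ramadanov's conjecture holds on a set of domains that is open in the $C^2$ topology, is dense in the $C^\infty$ topology, and contains all domains biholomorphic to the ball.
\end{theorem}

We do not settle the conjecture in general. Also, $\varepsilon$ comes from a compactness argument and is not explicit.

\subsection{The obstruction function}
Fefferman's complex Monge--Amp\`ere equation has a formal solution that is smooth up to the boundary if and only if a local CR invariant $\calO$ vanishes; see \cite{Gr}. The \emph{strong Ramadanov conjecture} asks whether $\calO=0$ forces a domain in $\bC^{n+1}$ to have spherical boundary. The domains with $\calO=0$ are the critical points of the total $Q'$-curvature \cite{HMM}. Our proof uses only the linear part of the equation, which is the same for $\calO$ and for $\psi|_{\pa\Omega}$.

\begin{theorem}\label{obstruction}
The Main Theorem and the first part of Theorem \ref{closed} remain true when the condition $\psi=0$ on the boundary is replaced by $\calO=0$.
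\end{theorem}

\subsection{A comparison to earlier rigidity results}
In higher dimensions, Hirachi \cite{Hi} proved the conjecture for real ellipsoids near the ball. Lu and Tian \cite{LT} proved an analogue for the Szeg\H{o} kernel of circle bundles over $\bC P^n$, for fiber metrics that are $C^{2n+4}$ close to the standard one. Local rigidity for circle bundles over compact Hermitian symmetric spaces was recently obtained by Lu and Shi \cite{LS} and by Loi, Palmieri and Zuddas \cite{LPZ}. Each of these results concerns a special family of hypersurfaces.

For general perturbations of the ball, the closest work is the second variation formula of Hirachi, Marugame and Matsumoto \cite{HMM}, which gives infinitesimal rigidity for the equation $\calO=0$. As far as I know, Hirachi has also announced rigidity under perturbations that are small in a smooth topology, but I am not aware of a published proof. Proposition \ref{main}(b) below is a statement of that kind, and I claim no priority for it. Curry and Ebenfelt \cite{CE} treated the equation $\calO=0$ in $\bC^2$.

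The new point is Proposition \ref{main}(a), which passes from $C^2$ to $C^\infty$. This cannot be a regularity statement for the defining function. Indeed, biholomorphic images of the ball can converge in $C^2$ while their third derivatives blow up. The gain of regularity takes place only in the intrinsic geometry.

\subsection{An overview of the proof}
We regard the coefficients of Moser's normal form as functions on the bundle of all normalizations. This removes the action of biholomorphic maps. The coefficients satisfy an infinite semilinear system, whose linear part is a module over the enveloping algebra of the Heisenberg group. We prove a Liouville theorem for this module when $n\ge2$, and turn it into interior estimates by Simon's scaling method \cite{Si}.

These estimates hold below a certain regularity scale, and it remains to bound that scale from below. Here we follow the pattern of Anderson's argument for the harmonic radius \cite{An}. If the scale tends to zero, the $C^2$ hypothesis makes the magnified hypersurfaces converge to the Heisenberg quadric as sets. A capacity estimate shows that the intrinsic charts converge to quasiconformal maps into the quadric. These limits are CR, so they are smooth by a theorem of Capogna, Citti, Le Donne and Ottazzi \cite{CCLO}. Hence the intrinsic limit is the Heisenberg group as well, and this contradicts the choice of scale.

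In \S\ref{setup} we state the main proposition, deduce the theorems from it, and prove the two analytic tools. Its two parts are proved in \S\ref{compactness} and \S\ref{rigidity}. The Appendix computes the linear part of $\psi|_{\pa\Omega}$.

\section{Formulation of the problem and the main tools}\label{setup}

From now on $n\ge2$, and all hypersurfaces are smooth and strictly pseudoconvex.

\subsection{The Heisenberg group and Moser's normal form}
We use coordinates $(z,w)\in\bC^n\times\bC$ with $w=u+iv$. We identify the quadric $v=|z|^2$ with the Heisenberg group $\bH$, with coordinates $(z,u)$. Its Lie algebra $\fh$ has the complex basis of left-invariant fields
$$
Z_\alpha=\pa_{z_\alpha}+i\ol z_\alpha\pa_u,\qquad \ol Z_\alpha,\qquad T=\pa_u .
$$
Let $U$ be the complex enveloping algebra of $\fh$. We give degree $1$ to $z,\ol z,Z,\ol Z$ and degree $2$ to $u,w,T$. We write $\delta_t$ for the dilations and $B(x,r)$ for the Carnot--Carath\'eodory balls, and put $B_r=B(0,r)$.

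Set
$$
\Delta=\tfrac12\sum(Z_\alpha\ol Z_\alpha+\ol Z_\alpha Z_\alpha),\qquad L_\lambda=\Delta-i\lambda T .
$$
The operators $L_\lambda$ commute, and $L_\lambda$ is hypoelliptic for $|\lambda|<n$; see \cite{FS}. From $[Z_\alpha,\ol Z_\beta]=-2i\delta_{\alpha\beta}T$ we get
\begin{equation}\label{comm}
L_n=\sum Z_\alpha\ol Z_\alpha,\quad
\ol Z_\alpha L_\lambda=L_{\lambda-2}\ol Z_\alpha,\quad
L_nL_{n+2}=\sum Z_\alpha Z_\beta\ol Z_\beta\ol Z_\alpha ,
\end{equation}
together with the conjugate identities, in which $\lambda$ changes sign.

Let $\calF$ be the space of real formal power series in $z,\ol z,u$. Let $\fv$ be the graded space of formal holomorphic vector fields at $0$, with constant terms allowed. Define
$$
\calL\colon\fv\to\calF,\qquad \calL\xi=-2\Re\,\xi(v-|z|^2)\big|_{v=|z|^2}.
$$
We use the following results of Chern and Moser \cite{CM}.

The kernel of $\calL$ is the algebra $\fg=\fg_{-2}\oplus\dots\oplus\fg_2\cong\mathfrak{su}(n+1,1)$ of infinitesimal automorphisms of the quadric. Its image has a graded $U(n)$-invariant complement $\calN$, the space of normal forms, which starts in degree $4$. At each point $x$ of a hypersurface $M$ there is a formal biholomorphism $\phi$ with $\phi(0)=x$ that maps
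$$
N(A)\colon\ v=|z|^2+A(z,\ol z,u),\qquad A\in\calN,
$$
to $M$. We call $\phi$ a \emph{frame}. The frames form a smooth bundle $\calG\to M$ of total dimension $\dim\fg$, whose fiber is the isotropy group of the quadric.

Write $A_k$ for the part of $A$ of degree $k+2$, and give its coefficients \emph{weight} $k$. Thus $k\ge2$, and each $A_k$ is a vector-valued function on $\calG$. The hypersurface is spherical if and only if $A_2\equiv0$.

The Taylor series of a CR diffeomorphism is a formal biholomorphism. Hence $\calG$ and $A$ depend only on the CR structure of $M$. Each $A_k$ is computed from a finite jet of that structure.

The pairing $(a,F)\mapsto(aF)(0)$ identifies $U$ with the graded dual of $\calF\otimes\bC$. The complexified image of $\calL$ consists of the series $g+\sum\ol z_\alpha f_\alpha$, with $g,f_\alpha$ formal CR functions, plus their conjugates. The series $g+\sum\ol z_\alpha f_\alpha$ are exactly those killed by all $\ol Z_\alpha\ol Z_\beta$. Therefore the linear functions on $\calN\cong\calF/\calL\fv$ form the left ideal
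\begin{equation}\label{ideal}
I=\Big(\sum U\ol Z_\alpha\ol Z_\beta\Big)\cap\Big(\sum UZ_\alpha Z_\beta\Big).
\end{equation}
We write $I_k$ for its part of degree $k+2$. An element of $I_k$ is a component of $A_k$, and we also regard it as a function on $\calG$.

\subsection{Differentiation of the normal form}
We identify an element of $\fg_{-2}\oplus\fg_{-1}$ with the real left-invariant field on $\bH$ that has the same value at $0$.

\begin{lemma}\label{parallel}
There are vector fields $X^*$ on $\calG$, depending linearly on $X\in\fg$, which trivialize $T\calG$, are preserved by CR diffeomorphisms, and have the following properties.
\begin{itemize}
\item[(i)] If $X\in\fg_i$, then $X^*A_k$ is a universal polynomial in $A$ of weight $k-i$ with no constant term. The structure functions of the fields $X^*$ are universal polynomials in $A$.
\item[(ii)] The fields with $i\ge0$ span the tangent spaces of the fibers, and $\fg_0$ acts on $A$ by rotations and dilations. For $X\in\fg_{-1}$, the vector $X^*_\phi$ projects to $\phi'(0)X$.
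\item[(iii)] If $X\in\fg_{-2}\oplus\fg_{-1}$ and $a\in I$, then the linear part of $X^*a$ is $Xa\in I$.
\end{itemize}
\end{lemma}

\begin{proof}
A curve $\phi_t$ in $\calG$ gives a field $\xi=(\phi^{-1})_*\dot\phi\in\fv$. Differentiating the condition $\phi_t(N(A_t))=M$, we obtain
$$
\dot A=-2\Re\,\xi(v-|z|^2-A)\big|_{N(A)}=\calL\xi+R_A\xi .
$$
Here $R_A$ is real linear in $\xi$ and vanishes for $A=0$. It raises the degree by at least two more than $\calL$ does.

Fix a graded complement $\fv_0$ of $\fg$ in $\fv$, and write $\xi=X+\eta$ with $X\in\fg$ and $\eta\in\fv_0$. Since $\calL\colon\fv_0\to\calF/\calN$ is bijective, the condition $\dot A\in\calN$ determines $\eta$ and $\dot A$ from $X$, one degree at a time. Their coefficients are polynomials in $A$ of the appropriate weights, and they vanish for $A=0$.

Thus $\dot\phi\mapsto X$ is injective, and hence bijective by dimension. We define $X^*$ by its inverse. The form $\xi$ satisfies the Maurer--Cartan equation, whose $\fg$-component gives the structure functions. This proves (i).

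For (ii), note that $\eta(0)=0$ for reasons of degree, and that $\eta=0$ for $X\in\fg_0$ because $\calN$ is invariant. In (iii), $X$ generates left translations, so $R_AX=X^RA$, where $X^R$ is the corresponding right-invariant field. The linear part of $\dot A$ equals $X^RA$ modulo $\calL\fv$. Finally, $(aX^RA)(0)=(XaA)(0)$.
\end{proof}

By (i), the equations for $A_{\le k}=(A_2,\dots,A_k)$ along a fiber form a closed triangular system that vanishes at $A=0$. Suppose that $A_{\le k}(\phi)$ is bounded, and that $\phi'$ lies at bounded distance from $\phi$ in the same fiber. Then Gronwall's inequality gives
\begin{equation}\label{fiber}
|A_{\le k}(\phi')|\le C\,|A_{\le k}(\phi)| .
\end{equation}

\subsection{Main Proposition}
Consider the operator
$$
P=L_{n+2}L_n\cdots L_{-n}L_{-n-2},
$$
which has $n+3$ factors. By \eqref{comm}, $P\in I_{2n+4}$.

\begin{definition}
A polynomial $\calE(A)$ of weight $2n+4$ is \emph{admissible} if its linear part is a nonzero multiple of $P$. A hypersurface is a \emph{solution} of $\calE=0$ if $\calE(A)$ vanishes on its frame bundle.
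\end{definition}

\begin{proposition}\label{main}
Let $\calE$ be admissible, and let $M_j\subset\bC^{n+1}$ be closed solutions of $\calE=0$.

\smallskip\noindent
{\rm(a)} Suppose that $M_j$ converges in $C^2$ to a closed smooth strictly pseudoconvex hypersurface $M$. Then, along a subsequence, there are diffeomorphisms $M\to M_j$ under which the CR structures converge in $C^\infty$ to that of $M$.

\smallskip\noindent
{\rm(b)} Suppose that there are diffeomorphisms $S^{2n+1}\to M_j$ under which the CR structures converge in $C^\infty$ to the standard one. Then $M_j$ is spherical for large $j$.
\end{proposition}

\begin{proof}[Proof of the theorems by using Proposition \ref{main}]
By \cite{F2} and \cite{Gr}, the values of $\psi$ and $\calO$ at the origin of normal coordinates are polynomials in $A$ of weight $2n+4$. Under a change of coordinates they are multiplied by nonzero factors. The first polynomial is admissible by Lemma \ref{linear} in the Appendix. The second is admissible because the linearization of $\calO$ is a nonzero multiple of the CR invariant $(n+3)$rd power of the sub-Laplacian \cite{HMM}, which on $\bH$ is a multiple of $P$ \cite{GG}. So Proposition \ref{main} applies to both equations, and part (a) gives the first part of Theorem \ref{closed} for both.

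Let $\Omega$ be biholomorphic to the ball, so that $\pa\Omega$ is CR equivalent to the sphere \cite{F1}. Let $\Omega_j\to\Omega$ in $C^2$, where each $\pa\Omega_j$ is a solution. By (a) and (b), $\pa\Omega_j$ is spherical along a subsequence. Being compact and simply connected, it is then CR equivalent to the sphere by the developing map. The Hartogs--Bochner theorem extends this equivalence and its inverse to the interior. Hence no sequence of counterexamples converges to $\Omega$, which is the second statement of the Main Theorem.

A closed hypersurface whose principal curvatures lie in $[1,1+\varepsilon]$ is convex. After a translation, it tends to the unit sphere in $C^2$ as $\varepsilon\to0$. This gives the first statement, and Theorem \ref{obstruction} as well.

Finally, the condition $\psi|_{\pa\Omega}\not\equiv0$ is $C^2$ open by (a). It is $C^\infty$ dense, because adding $t|z|^{2n+6}$ to the graph near the origin of normal coordinates changes $\calE$ by a nonzero multiple of $t$. This completes Theorem \ref{closed}.
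\end{proof}

\subsection{Two tools}
We fix an admissible $\calE$. The linearized problem is described by the graded left $U$-module
$$
\calM=I/UP .
$$
We write $\calM_{\ge m}$ for its submodule of weights $\ge m$.

\subsubsection{A Liouville theorem}
Four of the factors of $P$ fail to be hypoelliptic. The next lemma says that they do no harm on $I$.

\begin{lemma}\label{liouville}
Every $U$-linear map $f\colon\calM_{\ge m}\to\calS'(\bH)$ takes its values in the polynomials.
\end{lemma}

\begin{proof}
Put $E_\lambda=P/L_\lambda$ for $\lambda=n+2,n,\dots,-n-2$. Consider the elements
\begin{equation}\label{blist}
E_\lambda\ \ (|\lambda|\le n-2),\qquad \ol Z_\alpha E_n,\qquad \ol Z_\alpha\ol Z_\beta E_{n+2},
\end{equation}
and their conjugates. We first check that they lie in $I$.

Each element in \eqref{blist} has the right factor $L_{-n}L_{-n-2}$, so it lies in the second ideal in \eqref{ideal}. The first element also has the right factor $L_nL_{n+2}$. By \eqref{comm}, the second lies in $U\ol Z_\alpha L_{n+2}=UL_n\ol Z_\alpha$, and the third lies in $U\ol Z_\alpha\ol Z_\beta$. So they all lie in the first ideal as well.

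Next, by \eqref{comm},
$$
L_\lambda E_\lambda=P,\qquad
L_{n-2}\ol Z_\alpha E_n=\ol Z_\alpha P,\qquad
L_{n-2}\ol Z_\alpha\ol Z_\beta E_{n+2}=\ol Z_\alpha\ol Z_\beta P .
$$
Since $n\ge2$, the operator $L_{n-2}$ is hypoelliptic. Thus, for each $b$ in our list, $f(T^mb)$ is a tempered solution of a homogeneous, left-invariant, hypoelliptic equation. By Geller's theorem \cite{Ge}, such a solution is a polynomial.

Lagrange interpolation gives $T^{n+2}=\sum c_\lambda E_\lambda$. Let $a\in I$ have weight $\ge m$. By \eqref{ideal}, every $aE_\lambda$ lies in the left ideal generated by the elements $b$. Hence $T^{m+n+2}f(a)$ is a polynomial, and so
$$
f(a)=\sum_{l\le N}u^lf_l(z),\qquad f_l\in\calS'(\bC^n).
$$

The ideal $I$ is graded by the number of $Z$'s minus the number of $\ol Z$'s, and we may assume that $a$ is homogeneous for this grading. Then $aP=P'a$, where $P'$ is again a product of $n+3$ operators $L_\lambda$. Therefore $P'f(a)=0$. Modulo terms containing $\pa_u$, the operator $P'$ is a power of the Laplacian of $\bC^n$. So $f_N$ is polyharmonic and tempered, hence a polynomial. Descending induction on $l$ gives the same conclusion for every $f_l$.
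\end{proof}

We shall apply this lemma with $m$ large. It is important that the order of the equations does not grow with $m$.

\begin{lemma}\label{presentation}
There is an $m_0\ge2n+5$ such that the following holds for $m\ge m_0$. We have $I_m=\fg_{-1}I_{m-1}$. The module $\calM_{\ge m}$ is generated by $I_m$, with relations of degree at most $2$.
\end{lemma}

\begin{proof}
Since $U$ is Noetherian, $I$ and $\calM$ are finitely presented. Choose $m_0$ larger than the weights of their generators and relations. The statements on generation follow because $U$ is generated by $\fg_{-1}$.

The minimal relations of a graded $U$-module are given by its Lie algebra homology $H_1(\fh,\cdot\,)$. Consider the exact sequence
$$
H_2(\fh,\calM/\calM_{\ge m})\to H_1(\fh,\calM_{\ge m})\to H_1(\fh,\calM).
$$
The space $\Lambda^2\fh$ has degrees $2$ and $3$, so the first term has weights at most $m+2$. The last term has weights less than $m_0$.
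\end{proof}

\subsubsection{Interior estimates}

\begin{definition}
A \emph{regular chart} of $M$ is a smooth contact embedding $\Phi\colon B_1\to M$ such that the pulled back complex structure $J$ satisfies
$$
\|J-J_0\|_{C^\kappa(B_1)}\le\epsilon_0 .
$$
Here $J_0$ is the standard structure, and both are written in the left-invariant frame.
\end{definition}

We fix $\kappa$ large and $\epsilon_0$ small, depending only on $n$. Over a regular chart, the normalization of Chern and Moser with standard initial data gives a section $s$ of $\calG$ and a trivialization. For $\kappa$ large enough, the functions $A_{<m_0}\circ s$ are bounded. Also, the fields $X^*$ and their dual forms are bounded in $C^3$ near the section. These bounds depend only on $n$.

We write $a$ for $a\circ s$. Let $X_1,\dots,X_{2n}$ be a real basis of $\fg_{-1}$, and let $\wh X_b$ be the projection to $B_1$ of $X_b^*$ along $s$. Then
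$$
\wh X_b=\sum e_b^cX_c,\qquad s_*\wh X_b=X_b^*+\sum\gamma_b^YY^*,
$$
where $Y$ runs over a basis of $\fg_0\oplus\fg_1\oplus\fg_2$. The functions $e$, $e^{-1}$ and $\gamma$ are bounded in $C^2$, and the matrix $e$ is conformally symplectic. By Lemma \ref{parallel},
\begin{equation}\label{system}
\wh X_b\,a=X_ba+R_b(a),\qquad a\in I_k .
\end{equation}
On the right, $X_ba$ is an element of $I_{k+1}$. The remainder $R_b(a)$ is the sum of a polynomial of weight $k+1$ with no linear part, and of functions $\gamma_b^Y$ times polynomials of weight $\le k$. None of these polynomials has a constant term.

\begin{lemma}\label{estimate}
For each $m$ there is a constant $C_m$ such that, in every regular chart of a solution,
$$
\sup_{B_{1/2}}|A_m|\le C_m\sup_{B_1}|A_{<m_0}| .
$$
\end{lemma}

\begin{proof}
We argue by induction on $m\ge m_0$, shrinking the ball slightly at each step. So assume that $\mu=\sup_B|A_{<m}|$ is bounded, where $B\Subset B_1$ is a ball. We must bound $A_m$ by $C\mu$ on a smaller ball. Let $[\,\cdot\,]_{x,r}$ be the H\"older seminorm of exponent $1/2$ on $B(x,r)$, and put $\Lambda_{x,r}=\sup_{B(x,r)}|A_{\le m}|$.

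\medskip\noindent
{\em Step 1: The equations for $A_m$.}
Fix a ball $B(x,r)\subset B$ and write $\Lambda=\Lambda_{x,r}$. All weights are at least $2$. Hence a nonlinear monomial of weight $\le m+2$ involves only $A_{\le m}$, and has at most one factor of weight $m$. Such a monomial is $O(\Lambda)$.

Applying the fields $X_b^*$ to $\calE=0$ shows that every element of $UP$ equals a sum of nonlinear monomials of the same weight. So the elements of $UP$ of weight $\le m+2$ are $O(\Lambda)$.

For $a\in I_m$ we have $R_b(a)=O(\Lambda)$. By Lemma \ref{presentation} and \eqref{system}, each component of $A_{m+1}$ is therefore a linear combination of the $\wh X_bA_m$, up to $O(\Lambda)$. For $a\in I_{m+1}$, the only terms of $R_b(a)$ that are not $O(\Lambda)$ have the form $\gamma A_{m+1}$. Up to $O(\Lambda)$, they are linear combinations of the $\wh X_b(\gamma A_m)$.

Let $D$ be a relation of degree $1$ or $2$ among the generators of $\calM_{\ge m}$, written as a polynomial in the $X_b$. Let $\wh D$ be the same polynomial in the $\wh X_b$. Using \eqref{system} once or twice, we get
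\begin{equation}\label{divform}
\wh DA_m=\sum\wh X_bf_b+f_0,\qquad |f_b|+|f_0|\le C\Lambda ,
\end{equation}
with $f_b=0$ if $D$ has degree $1$.

\medskip\noindent
{\em Step 2: Scaling.}

\begin{claim}
For each $\tau>0$ there is a $C_\tau$ such that, whenever $B(x,r)\subset B$,
\begin{equation}\label{schauder}
[A_m]_{x,r/2}\le\tau[A_m]_{x,r}+C_\tau r^{-1/2}\Lambda_{x,r}.
\end{equation}
\end{claim}

If not, there is a sequence of examples that violate \eqref{schauder} with $C_\tau=j$. Put $h=[A_m]_{x,r/2}$. Choose $y,y'\in B(x,r/2)$, at distance $t$ from each other, with
$$
|A_m(y)-A_m(y')|\ge\tfrac12ht^{1/2}.
$$
Then $t^{1/2}\le4\Lambda/h\le4r^{1/2}/j$. Hence the functions
$$
V_j(p)=\frac{A_m(y\cdot\delta_tp)-A_m(y)}{h\,t^{1/2}}
$$
are defined on balls that exhaust $\bH$, and their seminorms are at most $1/\tau$. A subsequence converges locally uniformly to a nonconstant function $V$, with $V(0)=0$ and with seminorm at most $1/\tau$.

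After scaling, the functions on the right of \eqref{divform} are bounded by $Ct^{1/2}\Lambda/h$, which tends to zero. The fields $\wh X_b$ converge to left-invariant fields. These differ from the $X_b$ by an automorphism of $\bH$, and after applying it we may assume that they are the $X_b$. So $DV=0$ for all relations of degree $1$ or $2$.

If $D$ has degree $0$, then all $X_bDV$ vanish, and $V(0)=0$ gives $DV=0$. By Lemma \ref{presentation}, $V$ defines a $U$-linear map $\calM_{\ge m}\to\calS'(\bH)$. By Lemma \ref{liouville}, $V$ is a polynomial. A polynomial with finite seminorm is constant. This contradiction proves the claim.

\medskip\noindent
{\em Step 3: Absorption.}
For $a\in I_{m-1}$, equation \eqref{system} reads $\wh X_b\,a=X_ba+O(\mu)$. We integrate it along the flow of $\wh X_b$ for time $\theta r$, with $\theta$ small. Since the elements $X_ba$ span $I_m$, this gives
\begin{equation}\label{interp}
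\Lambda_{x,r}\le C(\theta r)^{1/2}[A_m]_{x,2r}+C\mu/(\theta r).
\end{equation}
Together with \eqref{schauder}, it yields for every $\tau>0$ the inequality
$$
r^{3/2}[A_m]_{x,r/2}\le\tau r^{3/2}[A_m]_{x,2r}+C'_\tau\mu .
$$

Let $K$ be the supremum of the left-hand side over all balls with $B(x,4r)\subset B$. It is finite because $A_m$ is smooth on $\ol B$. Any two points of $B(x,2r)$ are joined by a chain of boundedly many balls of radius $r/4$ centered in $B(x,2r)$. Hence $r^{3/2}[A_m]_{x,2r}\le CK$. For small $\tau$ we conclude that $K\le C\mu$. Now \eqref{interp} completes the induction.
\end{proof}

\section{Proof of Proposition \ref{main} (a): from $C^2$ to $C^\infty$}\label{compactness}

Let $\rho_j\to\rho$ be defining functions of $M_j$ and $M$ that converge in $C^2$. All constants below are independent of $j$. For $p,q\in M_j$ put
$$
d_j(p,q)=\big(|\pa\rho_j(p)(q-p)|^2+|q-p|^4\big)^{1/4}.
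$$
Write $M_j$ near $p$ as a graph over its tangent space, with coordinates $(z,u)$, where $z$ runs over the complex tangent space. Then $d_j(p,q)$ is comparable to $|z|+|u|^{1/2}$. The following facts use only the $C^2$ bound. We put $Q=2n+2$.

\begin{itemize}
\item[(D1)] The function $d_j$ is a quasi-distance, and its balls of radius $r\le1$ have volume comparable to $r^Q$.
\item[(D2)] The derivative of $d_j(p,\cdot)$ in complex tangential directions is bounded. Indeed, $\pa\rho_j(p)V=O(|p-q|)$ for a unit complex tangent vector $V$ at $q$.
\item[(D3)] There is a $c_0>0$ with the following property. If $d_j(p,q)=r\le c_0$, then $q$ can be joined to $p$ inside $\{d_j(p,\cdot)\le Cr\}$. It can also be joined, inside $\{d_j(p,\cdot)\ge r/C\}$, to a point with $d_j(p,\cdot)>c_0$. For both curves one can take $t\mapsto(tz,t^2u)$.
\end{itemize}

We call a regular chart of $M_j$ \emph{small} if its image has $d_j$-diameter at most $c_0$.

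\subsection{Three lemmas on charts}
The first lemma converts the estimates of \S\ref{setup} into compactness of CR structures.

\begin{lemma}\label{smoothchart}
Let $\Phi_j$ be regular charts of solutions. Then there are a ball $V\subset\mathbb R^{2n+1}$ of fixed size and embeddings $\chi_j\colon(V,0)\to(B_1,0)$, bounded in $C^1$ together with their inverses, with the following property. The CR structures pulled back by $\Phi_j\circ\chi_j$ subconverge in $C^\infty(V)$ to a strictly pseudoconvex CR structure.
\end{lemma}

\begin{proof}
By Lemma \ref{estimate} and \eqref{fiber}, every $A_k$ is bounded on a fixed neighborhood of $s(0)$ in $\calG$. Give $\calG$ the Riemannian metric for which the fields $X^*$, with $X$ in a fixed basis, are orthonormal. This metric and its inverse are bounded in $C^3$ in the original coordinates. So its normal coordinates at $s(0)$ exist on a ball of fixed size, and the change of coordinates is bounded in $C^1$ in both directions.

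By Lemma \ref{parallel}(i), all covariant derivatives of the curvature and of the fields $X^*$ are polynomials in $A$, and so are bounded. Hence the fields $X^*$ are bounded in $C^\infty$ in normal coordinates. Let $V$ be a small ball in the linear slice orthogonal to the fiber at $s(0)$, and let $\chi_j$ be its projection to $B_1$. By Lemma \ref{parallel}(ii), the CR structure on $V$ is obtained by projecting the fields $X^*$, $X\in\fg_{-1}$, along the vertical fields. It is therefore bounded in $C^\infty$. Its Levi form is uniformly positive because of the $C^1$ bounds on $\chi_j$ and $\chi_j^{-1}$.
\end{proof}

The second lemma relates the charts to the position of $M_j$ in $\bC^{n+1}$. Its proof is the modulus argument of Heinonen and Koskela \cite{HK}.

\begin{lemma}\label{qs}
There is a $\sigma>0$ such that the small regular charts of the $M_j$ are uniformly quasisymmetric as maps $B_\sigma\to(M_j,d_j)$.
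\end{lemma}

\begin{proof}
A weakly quasisymmetric embedding of a connected doubling space into a doubling space is quasisymmetric, quantitatively \cite[Theorem 10.19]{He}. This applies to $d_j$, since a fixed power of it is comparable to a metric. So let $x,y,y'\in B_\sigma$, where $y'$ is at distance $t$ from $x$ and $y$ is at distance at most $t$. Put
$$
a=d_j(\Phi(x),\Phi(y')),\qquad b=d_j(\Phi(x),\Phi(y)).
$$
We must bound $b/a$. We may assume that $b>2C^2a$, with $C$ as in (D3).

Let $g$ be the function on $M_j$ that equals $0$ where $d_j(\Phi(x),\cdot)\le Ca$, equals $1$ where $d_j(\Phi(x),\cdot)\ge b/C$, and is affine in $\log d_j(\Phi(x),\cdot)$ in between. Let $\theta$ be the contact form induced by $\rho_j$. By (D1) and (D2),
\begin{equation}\label{capacity}
\int_{M_j}|\nabla_bg|^Q\,\theta\wedge(d\theta)^n\le C'\Big(\log\frac b{C^2a}\Big)^{1-Q}.
\end{equation}
The integral on the left does not depend on the contact form. It therefore bounds the $Q$-energy of $g\circ\Phi$ on $B_1\subset\bH$, up to a constant.

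Now pull back the two curves given by (D3), starting at $x$ and at $y$, and stop them if they leave $B(x,2t)$. The first one reaches $y'$ or leaves this ball. The second one must leave it, because the chart is small. We obtain two continua in $\ol{B(x,2t)}$, each of diameter at least $t$, on which $g\circ\Phi$ equals $0$ and $1$ respectively.

By the Loewner property of $\bH$ \cite[\S5]{HK}, the $Q$-energy of such a function on a fixed multiple of $B(x,2t)$ has a positive lower bound depending only on $n$. This larger ball lies in $B_1$ if $\sigma$ is small. Comparison with \eqref{capacity} bounds $b/a$.
\end{proof}

The third lemma will be applied to transition maps.

\begin{lemma}\label{transition}
Let $f_j$ be CR diffeomorphisms between open subsets of two manifolds, each carrying strictly pseudoconvex CR structures that converge in $C^\infty$ to a strictly pseudoconvex limit. If $f_j$ converges locally uniformly to a homeomorphism, then it converges in $C^\infty$.
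\end{lemma}

\begin{proof}
Choose convergent contact forms $\theta_j$ and $\theta_j'$, and write $f_j^*\theta_j'=v_j^{2/n}\theta_j$. Then $v_j$ solves the CR Yamabe equation
$$
(2+2/n)\Delta_bv_j+R_jv_j=(R_j'\circ f_j)\,v_j^{1+2/n},
$$
in which the Webster curvatures $R_j$ and $R'_j$ are bounded.

The integral of $v_j^{2+2/n}$ over a ball is the volume of the image of that ball. So it is uniformly small on small balls, and it does not tend to zero on any fixed ball. Moser iteration and the Harnack inequality \cite[\S5]{JL} therefore bound $v_j$ locally from above and below. Then $f_j$ is locally uniformly Lipschitz for the Carnot--Carath\'eodory distances, and so is $R'_j\circ f_j$. The Folland--Stein estimates now bound two horizontal derivatives of $v_j$, and hence its full differential.

The action of $f_j$ on the frames at a point is determined by the horizontal differential of $f_j$ and the $1$-jet of $v_j$. So the lifts of $f_j$ map compact sets of frames into compact sets. These lifts preserve the fields $X^*$, which converge in $C^\infty$. Hence they are bounded in $C^\infty$, and so are the $f_j$.
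\end{proof}

\subsection{The regularity scale}
For $x\in M_j$ define
$$
r_j(x)=\sup\big\{\diam\Phi(B_\sigma):\ \Phi\text{ a small regular chart with }\Phi(0)=x\big\},
$$
where the diameter is taken for $d_j$. Put $r_j=\inf_xr_j(x)$. By Darboux's theorem, dilation and the compactness of $M_j$, we have $r_j>0$ for each $j$. Choose $x_j$ with $r_j(x_j)\le2r_j$. After passing to a subsequence, there are two cases. In each of them we define a limit hypersurface $\Sigma$.

\smallskip\noindent
{\em Case 1: $r_j$ is bounded below.} We put $\Sigma=M$.

\smallskip\noindent
{\em Case 2: $r_j\to0$.} The Levi polynomial gives holomorphic coordinates $(z,w)$ centered at $x_j$, uniformly bounded together with their inverses, in which
$$
\rho_j=v-|z|^2+O(|z||w|+|w|^2)+o(|z|^2+|w|^2).
$$
The second derivatives of the $\rho_j$ are equicontinuous. So, after magnification by $(z,w)\mapsto(z/r_j,w/r_j^2)$, the functions $r_j^{-2}\rho_j$ converge to $v-|z|^2$ in $C^2_{\rm loc}$.

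The coordinate change alters $d_j$ only by a bounded factor. Thus $d_j/r_j$ is uniformly comparable to a function that converges to a gauge distance on $\bH$. We put $\Sigma=\bH$, and in this case we regard $M_j$ in the magnified coordinates.

\begin{lemma}\label{convergence}
In either case, let $K\subset\Sigma$ be compact. Along a subsequence, there are contact embeddings $g_j$ of a neighborhood of $K$ into $M_j$ with two properties. They converge uniformly to the inclusion, and the pulled back CR structures converge in $C^\infty$ to that of $\Sigma$.
\end{lemma}

\begin{proof}
{\em Step 1: One chart.} Let $y\in K$, and choose $y_j\in M_j$ converging to $y$. A small regular chart remains small and regular when it is composed with $\delta_t$, $t\le1$. So there are small regular charts with
$$
\Phi_j(0)=y_j,\qquad \diam\Phi_j(B_\sigma)=r_j/2 .
$$
By Lemma \ref{qs} and the Arzel\`a--Ascoli theorem, they subconverge on $B_\sigma$ to a quasisymmetric embedding into $\Sigma$.

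Put $f_j=\Phi_j\circ\chi_j$, with $\chi_j$ as in Lemma \ref{smoothchart}, and with $V$ so small that $\chi_j(V)\subset B_\sigma$. The maps $\chi_j$ are uniformly bi-Lipschitz for the Carnot--Carath\'eodory distances. So, along a subsequence, the CR structures on $V$ converge smoothly, and $f_j$ converges uniformly to a quasiconformal embedding $f\colon V\to\Sigma$. By quasisymmetry, $f(V)$ contains a ball about $y$ whose radius does not depend on $y$.

\medskip\noindent
{\em Step 2: The limit is a smooth CR map.} We use two facts about a quasiconformal map between smooth sub-Riemannian contact manifolds.

First, such a map lies in the horizontal Sobolev space $W^{1,Q}_{\rm loc}$. At almost every point its differential is an isomorphism of the tangent Heisenberg groups; see \cite{MM} and \cite{CCLO}.

Second, if its horizontal differential is a similarity almost everywhere, then it is a smooth diffeomorphism \cite[Theorems 1.1 and 1.2]{CCLO}.

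The components of $f_j\colon V\to\bC^{n+1}$ are CR functions. So the components of $f$ are CR in the sense of distributions, and the horizontal differential of $f$ is complex linear almost everywhere. It also respects the Lie brackets. Hence it multiplies the Levi form by a positive number, that is, it is a similarity. Thus $f$ is a smooth CR diffeomorphism onto its image.

\medskip\noindent
{\em Step 3: Patching.} Apply Steps 1 and 2 at the points of a sufficiently fine finite net in $K$. This gives open sets $W_i\subset\Sigma$ covering $K$, and embeddings
$$
g_j^i=f_j\circ f^{-1}\colon W_i\to M_j .
$$
They converge uniformly to the inclusions, and the pulled back CR structures converge smoothly to that of $\Sigma$.

By a degree argument, the maps $(g_j^{i'})^{-1}\circ g_j^i$ are defined on any compact subset of $W_i\cap W_{i'}$ for large $j$. They converge uniformly to the identity, and hence smoothly by Lemma \ref{transition}.

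We shrink the $W_i$ slightly and add them one at a time. At each stage we use a cutoff function to interpolate, in coordinates, between the transition map and the identity. The result is a map $g_j$ on a neighborhood of $K$ such that every $(g_j^i)^{-1}\circ g_j$ tends smoothly to the identity. It is injective on balls of a fixed size and is uniformly close to the inclusion. So it is an embedding for large $j$.

Finally, the pulled back contact structures converge smoothly. By Gray's stability argument, composing $g_j$ with a diffeomorphism that tends smoothly to the identity makes it a contact map on a slightly smaller neighborhood.
\end{proof}

\subsection{Completion of the proof}
Suppose that Case 2 occurs. Apply Lemma \ref{convergence} with $K=\ol{B_{2R}}$. After composing with a left translation that tends to the identity, we may assume that $g_j(0)=x_j$. For fixed $R$ and large $j$, the map $g_j\circ\delta_R$ is a regular chart. It is small because $r_j\to0$. Therefore
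$$
2r_j\ge r_j(x_j)\ge\diam g_j(B_{\sigma R})\ge c\,\sigma R\,r_j ,
$$
where $c>0$ does not depend on $R$. For large $R$ this is a contradiction.

Hence Case 1 occurs. Lemma \ref{convergence} with $K=M$ then gives the required diffeomorphisms. \qed

\section{Proof of Proposition \ref{main} (b): rigidity of the sphere}\label{rigidity}

By Gray's theorem, we may assume that all the CR structures have the standard contact distribution of $S^{2n+1}$. Choose finitely many Cayley charts such that the images of $B_{1/2}$ cover the sphere. They are regular charts of $M_j$ for large $j$.

The frame bundle of the sphere is the group $G=PU(n+1,1)$. We identify the frame bundles of the $M_j$ with $G$ in such a way that the fields $X^*$ converge in $C^\infty_{\rm loc}$ to the left-invariant fields.

Let $\mu_j$ be the largest of the numbers $\sup_{B_1}|A_{<m_0}|$ over our charts. Then $\mu_j\to0$. If $\mu_j=0$, then $A_2\equiv0$ and $M_j$ is spherical. So suppose, for a contradiction, that $\mu_j>0$ along a subsequence.

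By Lemma \ref{estimate} and \eqref{fiber}, each $A_k/\mu_j$ is bounded on compact subsets of $G$. By Lemma \ref{parallel}(i), so are all its derivatives. Along a further subsequence, $A_k/\mu_j$ converges smoothly to a function $A_k^\infty$ on $G$ for every $k$. By the choice of $\mu_j$, these functions are not all zero.

All nonlinear terms are $O(\mu_j^2)$. Hence $A^\infty$ satisfies the linear parts of the equations of Lemma \ref{parallel}, and the linear part of $\calE=0$. Restrict it to the subgroup $\bH\subset G$ of translations. By Lemma \ref{parallel}(iii), we obtain a $U$-linear map
$$
\calM\to C^\infty(\bH),\qquad a\mapsto a(A^\infty)|_{\bH}.
$$

Along the fibers of $G\to S^{2n+1}$, the function $A^\infty_{\le k}$ transforms by a finite-dimensional representation of the isotropy group. In this representation $\fg_1\oplus\fg_2$ acts nilpotently, and the dilations act by powers. An element of $\bH$ is the product of an element of a maximal compact subgroup and an element of the isotropy group, and the latter has polynomially bounded coordinates. So our functions have polynomial growth. By Lemma \ref{liouville}, they are polynomials.

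Let $k$ be the least weight with $A_k^\infty\not\equiv0$. The algebra $\fg_1\oplus\fg_2$ lowers weights, so it kills $A^\infty_k$. Replacing a frame $\phi$ by $\phi\circ\delta_t$ multiplies $A_k^\infty$ by $t^k$. It multiplies the contact covector $\theta_\phi$ defined by the frame by $t^{-2}$. Thus $|A_k^\infty|\,\theta_\phi^{k/2}$ does not depend on the frame, and is a continuous density on the sphere.

The frames in $\bH$ define the Heisenberg contact form, which is a constant multiple of $|w+i|^2$ times the round one. It follows that
$$
|A_k^\infty|=O(|w+i|^{-k})\quad\text{on }\bH .
$$
A polynomial that tends to zero at infinity vanishes. Since $\bH$ is dense in the sphere, $A_k^\infty\equiv0$ on $G$. This contradiction proves (b). \qed

\section{Appendix}

\subsection{Calculation of the linear part of the logarithmic coefficient}
The next lemma belongs to the classical theory; compare \cite{Gr}. We include a proof because we need the exact factors of $P$.

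\begin{lemma}\label{linear}
The linear part of $\psi(0)$, as a polynomial in the normal form $A$, is a nonzero multiple of $(PA)(0)$.
\end{lemma}

\begin{proof}
Consider the domains $\{v>|z|^2+tF\}$, where $F$ has compact support and its Taylor series at $0$ is in normal form. By the Cayley transform, they form a smooth family of perturbations of the ball. The singularity of the Bergman kernel depends smoothly on $t$, by the construction in \cite{BS}. By Hadamard's formula \cite{Ko}, the derivative at $t=0$ of the kernel at the point $(0,i\epsilon)$ is a nonzero multiple of
$$
\int_\bH\frac{F(z,\ol z,u)}{\big((\epsilon+|z|^2)^2+u^2\big)^{n+2}}\,dV .
$$

Put $N=n+3$ and $\zeta=|z|^2+iu$. Only the part of $F$ of degree $2N$ contributes to the coefficient of $\epsilon^0\log\epsilon$. Let $F^\natural(\zeta,\ol\zeta)$ be the $U(n)$-average of this part. In polar coordinates for $\zeta$, that coefficient is a nonzero multiple of
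$$
\ell(F)=\int_{-\pi/2}^{\pi/2}F^\natural(e^{i\vartheta},e^{-i\vartheta})\cos^{n-1}\vartheta\,d\vartheta .
$$
This formula defines a $U(n)$-invariant functional on all polynomials, and $\ell(|z|^{2N})>0$. So $\ell(F)=(p(\Delta,T)F)(0)$ for a nonzero homogeneous polynomial $p$ of degree $N$. Expanding $\cos^{n-1}\vartheta$ gives
\begin{equation}\label{moments}
\ell(\zeta^j\ol\zeta^{N-j})=\pi\,2^{1-n}\binom{n-1}{j-2},
\end{equation}
which is zero unless $2\le j\le N-2$.

On $U(n)$-invariant functions we have
$$
L_\lambda=2(\zeta+\ol\zeta)\pa_\zeta\pa_{\ol\zeta}+(n+\lambda)\pa_\zeta+(n-\lambda)\pa_{\ol\zeta}.
$$
Let $\lambda=n+2l$, and write $(a)_j=a(a+1)\cdots(a+j-1)$. Comparing coefficients shows that
$$
F_l=\sum_{j=0}^N(-1)^j\,\frac{(-l)_j}{j!}\,\frac{(n+l)_{N-j}}{(N-j)!}\,\zeta^j\ol\zeta^{N-j}
$$
satisfies $L_\lambda F_l=0$. By Vandermonde's identity, $T^NF_l=(-i)^N(n)_N\ne0$. Hence $L_\lambda$ divides $p(\Delta,T)$ whenever $\ell(F_l)=0$.

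For $l=1,0,-n,-n-1$, the coefficients of $F_l$ with $2\le j\le N-2$ are all zero, so $\ell(F_l)=0$.

For an integer $l$ with $-n<l<0$, the two fractions in $F_l$ are polynomials in $j$, of degrees $-l-1$ and $n+l-1$. Their product has degree $n-2$. By \eqref{moments}, $\ell(F_l)$ is a multiple of the $(n-1)$st finite difference of this product, and so it vanishes too.

Thus all $N$ factors of $P$ divide $p(\Delta,T)$, and the lemma follows.
\end{proof}

\end{document}
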